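# Every polynomial-time computable number near 1 is the Turán density of a single hypergraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $k\ge3$ there is $\delta_k>0$ such that every polynomial-time computable real in $[1-\delta_k,1)$ is the Turán density of a single $k$-uniform hypergraph. In particular, single hypergraphs have transcendental Turán densities in every uniformity $k\ge 3$, which settles the single-hypergraph form of a question of Fox. Moreover, all rational and all algebraic numbers in this interval occur.

## 1. Introduction

The Turán density $\pi(\mathcal F)$ of a family of $k$-graphs is the limiting maximum edge density of an $\mathcal F$-free $k$-graph. Let $\Pi^k\subseteq\Pi^k_{\rm fin}\subseteq\Pi^k_\infty$ be the sets of Turán densities of single $k$-graphs, finite families and arbitrary families. Throughout, $k\ge3$.

**Previous results.** Liu and Pikhurko [14] proved that $\Pi^k_\infty$ contains an interval $[1-\delta,1)$. Finite families can have irrational density [4, 16], and density of arbitrarily large algebraic degree [13]. Fox asked whether they can have transcendental density (see [8, Question 1]). Li, Liu and Liu recently constructed such families, as reported in [12].

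Less is known for a single forbidden hypergraph.

- Tang and Zhou [17], and independently Ai, Ding, Liu and Yang [1], realized the values $1-q^{1-k}$. The latter authors also obtained algebraic numbers of unbounded degree.
- Xiao and Yang [18] showed that every real number field is generated by some element of $\Pi^k$.
- Chen and Liu showed that $\Pi^k$ is dense in $[k!/k^k,1]$ for all sufficiently large $k$, as reported in [18].
- Li and Liu [12] showed that comparing $\pi(F)$ with a certain fixed rational is undecidable for single $3$-graphs $F$.

To my knowledge, no transcendental element of $\Pi^k$ was known, nor any interval all of whose rational points lie in $\Pi^k$.

**New results.** A real number is *polynomial-time computable* if it can be approximated within $2^{-n}$ in time polynomial in $n$. These numbers form a real closed field $\mathbb P$, which is closed under the exponential function (see [11]).

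**Theorem 1.** *For every $k\ge3$ there is $\delta_k>0$ such that $\mathbb P\cap[1-\delta_k,1)\subseteq\Pi^k$.*

Thus $\Pi^k$ contains every algebraic number in $[1-\delta_k,1)$. It also contains $1-e^{-\sqrt p}$ for all large primes $p$. By the Lindemann–Weierstrass theorem, *$\Pi^k$ therefore contains an infinite algebraically independent set*. Some computability hypothesis is necessary, since every element of $\Pi^k_{\rm fin}$ is computable [10, Section 2].

One ingredient is a general reduction from families to single hypergraphs. Write $K_T^k$ for the complete $k$-graph on $T$ vertices, and $(q)_k=q(q-1)\cdots(q-k+1)$.

**Theorem 2.** *Let $T\ge k\ge3$, and let $q$ be sufficiently large in terms of $k$ and $T$ only. Let $\mathcal F$ be a nonempty finite family of $k$-graphs, each having a homomorphism to $K^k_T$. If $k=3$, assume that $\pi(\mathcal F)\ge0.99$. Then some single $k$-graph $F$ satisfies*
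$$\pi(F)=\frac{(q)_k}{q^k}+\frac{\pi(\mathcal F)}{q^{k-1}}.$$

**Method and credit.** We start from the idea that Tang and Zhou [17], following [6, 15], use to prescribe rational $\ell$-degree densities for $\ell>k/2$. They arrange vertex classes cyclically and let cyclic intervals govern the links of monochromatic sets. A bounded sample that inherits the degree condition then witnesses the cyclic structure, so finitely many forbidden graphs suffice.

We let the interval depend on a *label* carried by the monochromatic pair. This embeds a quadratic optimization problem in a Turán problem, and the cyclic symmetry fixes its coefficients exactly (Section 4). We design the quadratic problem so that its optimum runs a prescribed computation (Section 3).

Encoding computations through links, and the product and selection argument of Lemma 7, are related to arguments in [12, 18]. Those papers pass from families to single hypergraphs under additional structural hypotheses. Lemma 9 adapts [2, 7]. Lemma 10 is from [1], and we include a proof.

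## 2. Preliminaries

Forbidden hypergraphs have at least one edge. We write $F\to G$ if there is a homomorphism, that is, a vertex map sending each edge bijectively onto an edge. We say that $G$ *avoids* $\mathcal F$ if no $F\in\mathcal F$ satisfies $F\to G$.

A *weighting* $\mu$ is a probability measure on the vertex set. We also write $\mu$ for its powers. Let $P_G(\mu)$ be the probability that $k$ independent samples form an edge, and put $\lambda(G)=\max_\mu P_G(\mu)$. Let $\operatorname{lk}(v)$ be the set of ordered $(k-1)$-tuples that form an edge with $v$. Unmarked norms are Euclidean.

We use four standard facts.

**(F1)** $\pi(\mathcal F)=\sup\{\lambda(G):G\text{ avoids }\mathcal F\}$. See [10, Sections 2–3].

**(F2)** Suppose $G$ has an edge. Choose an optimal weighting $\mu$ of minimal support, and delete the vertices of weight zero. Then every two vertices lie in an edge, and $\mu(\operatorname{lk}(v))=\lambda(G)$ for every $v$ [5]. We call such a pair $(G,\mu)$ *minimal*.

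**(F3)** In a weighted $K_{q+1}$-free graph, $r$ independent samples form an $r$-clique with probability at most $(q)_r/q^r$, for $2\le r\le q$. To see this, apply (F2) to the hypergraph of $r$-cliques and use Maclaurin's inequality.

**(F4)** Give a $K_{q+1}$-free graph a positive weighting. If every vertex has non-neighbourhood (including itself) of weight less than $3/(3q-1)$, then the graph is $q$-colourable. This is the Andrásfai–Erdős–Sós theorem [3], applied to a blow-up.

## 3. A quadratic problem with a prescribed value

A *typed graph* is a graph whose vertices have types from a fixed finite set. One type is called the *root* type. The *label* of a pair of distinct vertices records the multiset of their two types and whether they are adjacent. For a weighting $x$, let $p_L(x)$ be the probability that two independent samples are distinct and have label $L$.

**Proposition 3.** *There are a finite set of types, positive rationals $W_L$, a constant $C$, a nondegenerate interval $Z$, and a nonconstant fractional-linear function $\theta$ over $\mathbb Q$ with the following property. For each $z\in\mathbb P\cap Z$ there are a class $\mathcal K$ of finite typed graphs, an integer $M\ge5$ and a vector $p^*$ such that:*

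**(K1)** *A finite typed graph is in $\mathcal K$ if and only if all its induced subgraphs on at most $M$ vertices are.*

**(K2)** *A member of $\mathcal K$ has at most one root, and each of its vertices has at most one neighbour of each type. Adding an isolated vertex of any non-root type preserves membership.*

**(K3)** *The supremum of $Q(x)=\sum_LW_Lp_L(x)$ over weighted members of $\mathcal K$ is $\theta(z)$, and every weighted member satisfies*
$$\|p(x)-p^*\|_\infty^2\le C\,(\theta(z)-Q(x)).$$

It is essential that the types, the $W_L$ and $C$ do not depend on $z$. The rest of this section proves the proposition.

### 3.1 Digits

Let $Z=[\frac12 10^{-10},10^{-10}]$. For rational $s\in(0,10^{-5})$, put
$$O_s=\{z\in Z:1-s^2/z\in\operatorname{int}Z\}.$$
These relatively open intervals have rational endpoints and cover $Z$. Fix a finite subcover, indexed by a set $S$ of *digits*. Fix a rational $\eta>0$ such that every subset of $Z$ of diameter at most $2\eta$ lies in a member of this subcover.

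Given $z\in\mathbb P\cap Z$, put $z_1=z$. At step $n$, compute a rational $r$ within $\eta$ of $z_n$. Let $s_n$ be the least digit with $Z\cap[r-\eta,r+\eta]\subseteq O_{s_n}$, and put $z_{n+1}=1-s_n^2/z_n$. Then
$$z_n\in Z,\qquad z_n(1-z_{n+1})=s_n^2. \tag{1}$$
The maps $y\mapsto1-s^2/y$, $s\in S$, are uniformly Lipschitz near $Z$, so step $n$ needs only $O(n)$ bits of $z$. Hence $s_n$ is computable in time polynomial in $n$.

Fix, independently of $z$, a one-tape Turing machine with the following behaviour. It starts with a program $w$, padded with blanks, on a tape of length $2^n$ between two walls. It finds $n$ by repeated halving on a spare track, in $O(n2^n)$ steps. It then simulates $w$ on input $n$, writes the resulting digit in the leftmost cell, and stays idle.

Take $w$ to be a polynomial-time program for $s_n$. There is $n_0$ such that, for $n\ge n_0$, the run fits on the tape and finishes in fewer than $4^n-1$ steps.

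Let $c(n,i,j)$ be the symbol in position $i$ at time $j$, where a symbol also records the state if the head is present. Each symbol at time $j+1$ is a fixed function of the three nearest symbols or walls at time $j$. For small $n$, we truncate $w$ if necessary and apply the same update rule, extended arbitrarily to all triples.

### 3.2 The class $\mathcal K$

Define an infinite graph $\Gamma_\infty$. Its vertices are a root $o=o_0$, *spine vertices* $o_1,o_2,\dots$, and *cells*
$$(n,i,j),\qquad n\ge1,\quad 0\le i<2^n,\quad 0\le j<4^n.$$
The vertices $o_n$ and $(n,i,j)$ have *depth* $n$. There are three kinds of edges.

- *Tree edges* join each non-root vertex to its parent. The parent of $o_n$ is $o_{n-1}$. The parent of $(n,i,j)$ is $(n-1,\lfloor i/2\rfloor,\lfloor j/4\rfloor)$, or $o$ if $n=1$.
- *Grid edges* join $(n,i,j)$ to $(n,i+1,j)$ and to $(n,i,j+1)$, when these exist.
- *Output edges* join $o_n$ to $(n,0,4^n-1)$ for $n\ge1$.

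The root has its own type. The type of $o_n$ records $n\bmod3$ and $s_n$. The type of a cell records $n\bmod3$, $i\bmod4$, $j\bmod4$, the symbol $c(n,i,j)$, and which of $i=0$, $i=2^n-1$, $j=0$ hold. We admit all formally possible types. Thus the number $N$ of non-root types is independent of $z$.

The types of the ends of an edge determine its kind and direction. We can therefore use the same terminology in other typed graphs. The *slot* of a cell is $(i\bmod2,j\bmod4)$, and spine vertices have a ninth slot.

Obtain $\Gamma^+$ from $\Gamma_\infty$ by adding infinitely many isolated vertices of each non-root type. Let $\mathcal K$ consist of the finite typed graphs all of whose induced subgraphs on at most $M$ vertices occur as induced subgraphs of $\Gamma^+$. Then (K1) and (K2) hold.

Each of the following rules holds in $\Gamma^+$ and forbids configurations whose order is bounded in terms of $|w|$ and $n_0$. Choose $M\ge5$ so large that they hold throughout $\mathcal K$.

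1. A vertex has at most one parent, and at most one child in each slot. The root has no parent. Apart from symbols and digits, a child's type is determined by its slot and its parent's type, as in $\Gamma_\infty$.

2. Let $u,v$ be cells with parents $u',v'$. Then $v$ is the right neighbour of $u$ exactly in two cases: $u'=v'$ and the slots are $(0,r),(1,r)$; or $v'$ is the right neighbour of $u'$ and the slots are $(1,r),(0,r)$. The analogous base-four rule governs vertical neighbours. There are no other grid edges.

3. A spine vertex and a cell, both having parents, are adjacent exactly when the cell has slot $(0,3)$ and their parents are either both the root or joined by an output edge.

4. A cell in row $0$ carries the appropriate letter of $w$ if a leftward path of length less than $|w|$ reaches a cell marked $i=0$. It is blank if it starts a leftward path of length $|w|$. Symbols in later rows obey the update rule whenever the cells needed to apply it are present.

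5. A spine vertex reached from the root by $n<n_0$ tree edges has digit $s_n$. If a spine vertex has at least $n_0$ ancestors, its digit is the one written in any adjacent cell.

Let $\Gamma\in\mathcal K$ have a root. By rule 1, following slots from the root gives its descendants (including the root itself) distinct *addresses* in $\Gamma_\infty$. No tree edge joins a descendant to a non-descendant.

**Lemma 4.** *If all cell addresses of depth at most $n$ are occupied, then the address map preserves types, edges and non-edges among the descendants of depth at most $n$.*

*Proof.* By rules 1–3 and induction on depth, the address map preserves adjacency, non-adjacency, and all type information except possibly symbols and digits. Each grid of depth at most $n$ is complete, so rule 4 determines its symbols row by row. Rule 5 then determines the digits. ∎

### 3.3 The quadratic form

Put $\rho=1/32$ and $t=\rho/(1+8\rho^2)$. For a tree edge $uv$, put $t_{uv}=t$ if the child is a cell, and $t_{uv}=s$ if the child is a spine vertex with digit $s$. For all other pairs put $t_{uv}=0$.

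Give a pair $uv$ the weight $1+t_{uv}$ if its types agree, and $2+t_{uv}$ otherwise. This weight depends only on the label, and defines $W_L$. If $m_\tau$ is the total $x$-weight of type $\tau$, then
$$Q(x)=2-\sum_\tau m_\tau^2-E_\Gamma(x),\qquad E_\Gamma(x)=\|x\|^2-2\sum_{\{u,v\}}t_{uv}x_ux_v. \tag{2}$$
Each vertex meets at most nine tree edges, and $t_{uv}\le 1/32$. Hence $E_\Gamma(y)\ge\frac12\|y\|^2$ for all real vectors $y$. The same holds for the corresponding form $E_\infty$ on $\ell^2(\Gamma_\infty)$.

Define $g$ on $\Gamma_\infty$ by
$$g(o)=1,\qquad g(n,i,j)=\rho^n,\qquad g(o_n)=\frac{s_n}{1-z_{n+1}}\,g(o_{n-1}).$$
Then $0<g\le\rho^n$ at depth $n$, and $\sum_{v\ne o}g(v)\le\frac13+\frac1{31}<1$. By (1) and the choice of $t$, the expression $g(u)-\sum_vt_{uv}g(v)$ vanishes for $u\neq o$. At $o$ it equals
$$\kappa=1-8t\rho-z>0.$$
Consequently,
$$E_\infty(ag+y)=\kappa a^2+E_\infty(y)\qquad\text{whenever }y(o)=0. \tag{3}$$

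Put
$$h=\Big(N+\frac1{1+\kappa}\Big)^{-1},\qquad\theta(z)=2-h.$$
This is a nonconstant fractional-linear function of $z$ over $\mathbb Q$. Let $m^*_\tau=h$ for non-root types, and let $m_o^*=h/(1+\kappa)$ for the root type. Completing the square shows that, whenever $\sum_\tau m_\tau=1$,
$$\sum_\tau m_\tau^2+\kappa m_o^2\ge h+\|m-m^*\|^2. \tag{4}$$

### 3.4 Proof of (K3)

Truncate $\Gamma_\infty$ at a large depth and give it the weights $m_o^*g$. Its non-root vertices have total weight less than $h$. So we can add isolated vertices of arbitrarily small weight until every non-root type has weight $h$. By (2) and (3), the resulting values of $Q$ tend to $\theta(z)$.

Now let $x$ be any weighting of any $\Gamma\in\mathcal K$. Suppose first that $\Gamma$ has a root. Let $x'$ be the restriction of $x$ to the non-descendants. Transfer the weights of the descendants to their addresses, and extend by zero to a vector $\tilde x$ on $\Gamma_\infty$. Write
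$$\tilde x=m_og+y,\qquad\varepsilon=(\|y\|^2+\|x'\|^2)^{1/2}.$$
Then $y(o)=0$.

Let $n\ge0$ be maximal such that all cell addresses of depth at most $n$ are occupied. A missing cell at depth $n+1$ gives
$$m_o\rho^{n+1}\le\|y\|. \tag{5}$$
By Lemma 4, the coefficients $t_{uv}$ among descendants can differ from those of $\Gamma_\infty$ only on the edges $o_{j-1}o_j$ with $j>n$. These differences change the quadratic form by at most
$$2\cdot10^{-5}\sum_{j\ge n}\tilde x(o_j)^2\le4\cdot10^{-5}\big(\|y\|^2+2m_o^2\rho^{2n}\big)\le\tfrac14\|y\|^2,$$
where the last step uses (5). By (3), it follows that $E_\Gamma(x)\ge\kappa m_o^2+\varepsilon^2/4$. If $\Gamma$ has no root, this holds with $m_o=0$ and $\varepsilon=\|x\|$. In both cases, (2) and (4) give
$$\theta(z)-Q(x)\ge\|m-m^*\|^2+\varepsilon^2/4. \tag{6}$$

It remains to control $p(x)$. Let $B$ be the set of descendants of depth at most $n$, or $B=\varnothing$ if there is no root. By Lemma 4, it is a common induced typed subgraph of $\Gamma$ and $\Gamma_\infty$. From (5) and the definition of $\varepsilon$,
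$$|x-m_og|\le\varepsilon\ \text{ on }B,\qquad x\le2\varepsilon\ \text{ on }\Gamma\setminus B,\qquad m_og\le\varepsilon\ \text{ on }\Gamma_\infty\setminus B.$$

Consider a sum $\sum x_ux_v$ over the ordered adjacent pairs with two prescribed types, or over the pairs $u=v$ of one prescribed type. By (K2), each vertex occurs at most once in each position. Also $\|x\|_1=1$ and $\|m_og\|_1\le2$. Hence this sum differs by $O(\varepsilon)$ from the corresponding sum for $m_og$ on $\Gamma_\infty$, with an absolute implied constant.

Each $p_L(x)$ is a fixed linear combination of such sums and of products $m_\tau m_{\tau'}$. Define $p_L^*$ by the same combination, using $m_o^*g$ and $m^*$. Then
$$\|p(x)-p^*\|_\infty=O(\varepsilon+\|m-m^*\|).$$
Together with (6), this proves (K3), and hence Proposition 3. ∎

## 4. The cyclic interval construction

Fix a positive integer $d$ such that every $dW_L$ is an integer. Put $\ell=\sum_LdW_L$, and partition $\{1,\dots,\ell\}$ into intervals $I_L$ of sizes $dW_L$. Let $b>2\ell$ be a sufficiently large constant. Neither $b$ nor any implied constant in this section depends on $z$.

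Fix $z\in\mathbb P\cap Z$ and write $\theta=\theta(z)$. Given disjoint, possibly empty, graphs $\Gamma_c\in\mathcal K$ for $c\in\mathbb Z_b$, form a $3$-graph $H$ on their union. Its edges are:

- all triples meeting three different parts;
- all triples $uvw$ such that $u,v\in\Gamma_c$ have label $L$ and $w\in\Gamma_{c+i}$ for some $i\in I_L$.

Call any such $H$ a *model*. Put
$$\lambda^*=\frac{(b)_3}{b^3}+\frac{3d\theta}{b^2}.$$
As $b$ is large, $0.99\le 1-3/b\le\lambda^*<1$.

**Lemma 5.** *The supremum of $\lambda(H)$ over models is $\lambda^*$. Moreover, if a weighting $\mu$ of a model has part weights $a_c$ and $P_H(\mu)\ge1-4/b$, then*
$$P_H(\mu)\le\lambda^*-\sum_c(a_c-1/b)^2.$$

*Proof.* Let $p^{(c)}$ be the label vector of the normalized weighting of $\Gamma_c$. If $a_c=0$, take $p^{(c)}=p^*$. Note that (K3) makes $p^*$ a limit of label vectors, with $\sum_L W_Lp_L^*=\theta$. We have
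$$P_H(\mu)=1-3\sum_ca_c^2+2\sum_ca_c^3+3\sum_ca_c^2R_c,\qquad R_c=\sum_Lp_L^{(c)}\sum_{i\in I_L}a_{c+i}.$$
Equal part weights and nearly optimal weighted graphs $\Gamma_c$ give values tending to $\lambda^*$. So it suffices to prove the stated inequality.

No edge lies inside a part, so $a:=\max_c a_c\le(4/b)^{1/3}$. Put
$$\delta_c=a_c-\frac1b,\qquad\Delta=\sum_c\delta_c^2,\qquad r_c=\sum_{i=1}^{\ell}|\delta_{c+i}|,\qquad u_c=\sum_Lp_L^*\sum_{i\in I_L}\delta_{c+i}.$$
Then $|u_c|\le r_c$ and $\sum_c r_c^2\le\ell^2\Delta$. The cyclic symmetry gives the key cancellation $\sum_cu_c=0$.

With $e_c=\|p^{(c)}-p^*\|_\infty\le1$, property (K3) yields
$$R_c-\frac{d\theta}b\le u_c+e_cr_c-\frac{e_c^2}{Cb}\le f_c,\qquad\text{where } f_c=u_c+\min(r_c,\,Cb\,r_c^2).$$
Since $|f_c|\le2r_c$ and $|a_c^2-b^{-2}|\le2a|\delta_c|$,
$$\sum_ca_c^2f_c\le\frac Cb\sum_cr_c^2+4a\sum_c|\delta_c|r_c=O(b^{-1/3})\Delta.$$
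Also $\sum_c a_c^2=1/b+\Delta$ and $\sum_c a_c^3=b^{-2}+O(a)\Delta$. Therefore
$$P_H(\mu)\le\lambda^*-\big(3-O(b^{-1/3})\big)\Delta\le\lambda^*-\Delta.\qquad∎$$

**Lemma 6.** *There is a finite family $\mathcal F_0$ with $\pi(\mathcal F_0)=\lambda^*$ that is avoided by every model.*

*Proof.* Let $\mathcal F_0$ consist of the $3$-graphs on at most $M'$ vertices that have no homomorphism to any model, where $M'$ is large in terms of $M$ and $b$. Lemma 5 and (F1) give $\pi(\mathcal F_0)\ge\lambda^*$. Suppose that a minimal pair $(G,\mu)$ avoids $\mathcal F_0$ and has $\lambda(G)>\lambda^*$. We show that $G$ is a subgraph of a model, contradicting Lemma 5.

Write $u\approx v$ if $\mu(\operatorname{lk}(u)\triangle\operatorname{lk}(v))<1/b$.

*Claim. If $X\subseteq V(G)$ and $|X|\le b!M^2$, then $G[X]$ embeds in a model so that $u,v\in X$ go to the same part exactly when $u\approx v$.*

Let $\nu$ be the empirical measure of a sample from $\mu$. By Chebyshev's inequality, there is a sample of size bounded in terms of $b$ and $M$ for which replacing $\mu$ by $\nu$ changes each of the following by at most $b^{-4}$: the value of $P_G$, and the measures of $\operatorname{lk}(u)$ and $\operatorname{lk}(u)\triangle\operatorname{lk}(v)$ for $u,v\in X$.

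Let $Y$ consist of $X$, the sample, and an edge through each pair in $X$. We choose $M'$ to exceed the resulting bound on $|Y|$. Then $G[Y]$ has a homomorphism to a model, and it is injective on $X$. Let $c(v)$ be the part receiving $v$. Applying Lemma 5 to the image of $\nu$ shows that all part weights are within $b^{-2}$ of $1/b$.

Let $A_c$ be the set of pairs $(y,y')\in Y^2$ for which $c,c(y),c(y')$ are distinct. Then
$$\nu(A_c)=1-\frac3b+O(b^{-2}),\qquad\nu(A_c\triangle A_{c'})=\frac4b+O(b^{-2})\quad(c\ne c').$$
A pair of $Y^2$ in $\operatorname{lk}(u)\setminus A_{c(u)}$ has both entries in parts within cyclic distance $\ell$ of $c(u)$. These pairs have measure $O(b^{-2})$. For $u\in X$ we also have $\nu(\operatorname{lk}(u))\ge1-3/b-b^{-4}$, so
$$\nu(\operatorname{lk}(u)\triangle A_{c(u)})=O(b^{-2}).$$
Since $b$ is large, the claim follows.

By the claim, $\approx$ is an equivalence relation with at most $b$ classes. Some injection from its classes to $\mathbb Z_b$ has the following property: for every $X$ with $|X|\le M^2$, the graph $G[X]$ embeds in a model with the prescribed assignment to parts. Otherwise, choose a failing set for each of the at most $b!$ injections, and apply the claim to their union to get a contradiction.

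Let $V_c$, $c\in\mathbb Z_b$, be the resulting parts of $G$. No edge lies inside a part. For distinct $u,v\in V_c$, there is an edge $uvw$, and $w\in V_{c+i}$ with $i\in I_L$ for a unique label $L$. Embedding two such edges together shows that $L=L(uv)$ is independent of $w$.

Take at most $M$ vertices of $V_c$, and embed them together with one edge through each of their pairs. This shows that their labels $L(uv)$ are those of a member of $\mathcal K$. The three labels of a triangle determine its three vertex types. Since $M\ge5$, any two triangles through a vertex assign it the same type. By (K1), the labels on all of $V_c$ therefore come from some $\Gamma_c\in\mathcal K$. (This is immediate if $|V_c|\le2$.) Thus $G$ is a subgraph of a model. ∎

The orders of the members of $\mathcal F_0$ depend on $z$. We next arrange that they all map to one fixed complete $3$-graph. Put $T=3b(N+1)$. Let $F\times K_T^3$ have vertex set $V(F)\times[T]$, with edges $\{(u,i),(v,j),(w,l)\}$ for $uvw\in F$ and distinct $i,j,l$.

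**Lemma 7.** *If $F\times K^3_T$ has a homomorphism to a model, then so does $F$.*

*Proof.* Let $f$ be the homomorphism. For each $u\in V(F)$, choose a $3$-set $S_u\subseteq[T]$ on which $f(u,\cdot)$ has constant part $c(u)$ and constant type $\tau(u)$.

Call $u$ *fixed* if $f(u,\cdot)$ is constant on $S_u$, and in that case map $u$ to this value. Otherwise $\tau(u)$ is not the root type, by (K2). In that case add a new isolated vertex of type $\tau(u)$ to $\Gamma_{c(u)}$, and map $u$ to it. The enlarged graphs still define a model.

Consider an edge $uvw$ of $F$. Any distinct $i\in S_u$ and $j\in S_v$ extend by a third index from $S_w$. If $c(u),c(v),c(w)$ are distinct, the edge is preserved. Otherwise we may assume that $c(u)=c(v)$ and $c(w)-c(u)\in I_L$. Then $f(u,i)$ and $f(v,j)$ are distinct and have label $L$ for all distinct $i\in S_u$, $j\in S_v$.

If $u$ and $v$ are both fixed, the edge is again preserved. This is always the case when $L$ is an adjacent label. Indeed, given $i,i'\in S_u$, choose $j\in S_v\setminus\{i,i'\}$. The vertices $f(u,i)$ and $f(u,i')$ are neighbours of $f(v,j)$ of the same type, so they coincide. The same argument applies to $v$.

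In the remaining case, $L$ is a non-adjacent label and one of $u,v$ goes to a new isolated vertex. So their images have label $L$, and the edge is preserved. ∎

**Proposition 8.** *For each $k\ge3$ there are an integer $T_k\ge k$ and a nondegenerate interval $J_k\subset(0,1)$ such that every element of $\mathbb P\cap J_k$ is the Turán density of a finite family of $k$-graphs, all of which map to $K^k_{T_k}$. Moreover, $J_3\subset[0.99,1)$.*

*Proof.* For $k=3$, use the family $\{F\times K_T^3:F\in\mathcal F_0\}$. Its members map to $K_T^3$. Its density is at most $\lambda^*$ because $F\times K_T^3\to F$, and at least $\lambda^*$ by Lemmas 5 and 7. The map $z\mapsto\lambda^*$ is a fixed nonconstant fractional-linear function over $\mathbb Q$. Take $J_3$ to be the image of $Z$.

We now pass from $k$ to $k+1$. The *cone* $\widehat G$ is obtained by adding one new vertex, the apex, to every edge of a $k$-graph $G$. Optimizing the weight of the apex gives $\lambda(\widehat G)=(\frac k{k+1})^k\lambda(G)$.

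If $\widehat F\to\widehat G$, then $F\to G$. Indeed, $F$ maps to the link of some vertex $v$ of $\widehat G$. If $v$ is the apex, this link is $G$. Otherwise it maps to $G$ by sending the apex to $v$.

Given a family $\mathcal F$ of $k$-graphs, let $\mathcal F'$ consist of the cones of its members and all $(k+1)$-graphs on at most $(k+2)^5$ vertices that map to no cone. If $G$ avoids $\mathcal F$, then $\widehat G$ avoids $\mathcal F'$.

Conversely, suppose a minimal pair $(G',\mu)$ avoids $\mathcal F'$. If no vertex lies in all edges, then some at most $k+2$ edges have empty intersection. Add an edge through each pair of their vertices. The resulting subgraph has at most $(k+2)^5$ vertices. Any homomorphism from it is injective on the union of the original edges, so it maps to no cone. This is a contradiction. Hence $G'$ is a cone over a $k$-graph avoiding $\mathcal F$.

Thus $\pi(\mathcal F')=(\frac k{k+1})^k\pi(\mathcal F)$. Take $J_{k+1}=(\frac k{k+1})^kJ_k$ and $T_{k+1}=\max(T_k+1,(k+2)^5)$. ∎

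## 5. Proof of Theorem 2

Write $\mathcal F=\{F_1,\dots,F_p\}$ and fix homomorphisms $\chi_j:F_j\to K_T^k$, where $V(K_T^k)=[T]$. Put
$$\gamma=\pi(\mathcal F),\qquad\lambda_q=(q)_k/q^k,\qquad\alpha=\lambda_q+\gamma q^{1-k}.$$
Implied constants in this section depend only on $k$ and $T$. A vertex set is *complete* if all its $k$-subsets are edges. The word *clique* refers to auxiliary graphs.

### 5.1 The forbidden hypergraph

Let $\Omega$ be the graph on $[q]^p\times[q+1]$ in which two vectors are adjacent if they differ in every coordinate.

**Lemma 9.** *Up to renaming colours, every proper $q$-colouring of $\Omega$ is the projection to one of the first $p$ coordinates.*

*Proof.* The normalized adjacency operator is the tensor product of those of the complete graphs. Its least eigenvalue is $-1/(q-1)$. The corresponding eigenspace is spanned by the mean-zero functions of a single one of the first $p$ coordinates.

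An independent set of density $a$ therefore satisfies $0\ge a^2-(a-a^2)/(q-1)$, so $a\le1/q$. Equality holds for every class of a $q$-colouring. Hence each class has an indicator of the form $1/q+\sum_{j\le p}f_j(\omega_j)$.

If two of the $f_j$ were nonconstant, this function would take at least three values. So each class has the form $\{\omega:\omega_j=i\}$. Disjointness forces the same $j$ for all classes. ∎

Form a graph $R$ by adding disjoint copies of the sets $V(F_j)$ to $\Omega$. For $v\in V(F_j)$, consider the vector whose $j$th coordinate is $q$ and whose other coordinates all equal $\chi_j(v)$. Join $v$ to all neighbours of this vector in $\Omega$.

If a proper $q$-colouring of $R$ restricts to the $j$th projection on $\Omega$, then every vertex of $V(F_j)$ has colour $q$. So by Lemma 9, *every proper $q$-colouring of $R$ makes some $V(F_j)$ monochromatic.*

Define $F$ as follows. Start with $V(R)$ and put the edges of each $F_j$ on $V(F_j)$. For each edge $uv$ of $R$, attach a *connector*:

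- put $w_0=u$ and $w_1=v$, and add new vertices $w_2,\dots,w_5$;
- for $0\le i\le3$, add an edge consisting of $w_i,w_{i+1},w_{i+2}$ and $k-3$ new vertices;
- add a copy of $K_T^k$ on $w_4,w_5$ and $T-2$ new vertices.

### 5.2 The lower bound

Take $q$ disjoint copies of a $k$-graph $G_0$ avoiding $\mathcal F$. Add all *transversal* edges, meaning the $k$-sets that meet $k$ different copies. The resulting $k$-graph has $\lambda\ge\lambda_q+\lambda(G_0)q^{1-k}$.

Two edges sharing a pair are either both transversal or both in one copy. No copy contains $K_T^k$, since $F_1\to K_T^k$. Hence a homomorphism from $F$ would send every connector edge to a transversal edge. It would therefore properly $q$-colour $R$, and so send some $F_j$ into one copy of $G_0$. This is impossible, so (F1) gives $\pi(F)\ge\alpha$.

### 5.3 The upper bound

Suppose that a minimal pair $(G,\mu)$ avoids $F$ and has $\lambda:=\lambda(G)>\alpha$.

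Define graphs $D_0\subseteq D_1\subseteq D_2=D$ on $V(G)$. A pair is in $D_0$ if it lies in a complete $T$-set. It is in $D_{j+1}$ if it lies in an edge of $G$ that contains a pair of $D_j$. Thus, for $j=1,2$,
$$\text{an edge containing a pair outside }D_j\text{ contains no pair of }D_{j-1}. \tag{7}$$
Let $a_j(v)$ be the weight of the non-neighbours of $v$ in $D_j$. A vertex counts as its own non-neighbour.

Every link has measure $\lambda\ge1-\binom k2/q$. By the union bound, a random tuple of $T$ or $T+1$ vertices consists of distinct vertices and is complete with probability $1-O(1/q)$. This remains true if one entry is prescribed. In particular, $a_j(v)=O(1/q)$ for all $j$ and $v$.

**Step 1: two configurations that cannot occur.** For every ordered adjacent pair of $D$, the connector maps to $G$ with $(w_0,w_1)$ sent to that pair. To see this, note that inside an edge containing $u,v$, the sequences
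$$u,v;\qquad u,v,x;\qquad u,v,x,u;\qquad u,v,x,y$$
reach any prescribed pair in at most two steps. So we reach a pair of $D_0$ in at most four steps. We take the remaining steps inside its complete $T$-set.

It follows that neither of the following exists.

**(A)** A $D$-clique $v_1,\dots,v_{q+1}$ with $\{v_1,\dots,v_T\}$ complete.

**(B)** A $D$-clique $v_1,\dots,v_q$ with $\{v_1,\dots,v_T\}$ complete, together with a homomorphism from some $F_j$ into the common $D$-neighbourhood of $v_1,\dots,v_{q-1}$.

In case (A), send $\omega\in\Omega$ to $v_{\omega_{p+1}}$, and send each $u\in V(F_i)$ to $v_{\chi_i(u)}$. In case (B), send $\omega$ to $v_{\omega_j}$, use the given map on $F_j$, and send $u\in V(F_i)$ to $v_{\chi_i(u)}$ for $i\neq j$. In both cases the edges of $R$ go to edges of $D$, and the edges of every $F_i$ are preserved. So $F\to G$, a contradiction.

**Step 2: $D$ is $K_{q+1}$-free.** The common $D$-neighbourhood of a complete $T$-set has weight $1-O(1/q)$. It is $K_{q+1}$-free because (A) does not occur. By (F3), the mean $\bar a$ of $a_2$ is therefore at least $1/q-O(q^{-2})$.

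Add $k-1$ random vertices to a fixed vertex $v$. By (7), the probability of getting an edge that is not a $D$-clique is at most $a_1(v)^{k-1}=O(q^{-2})$. Any two specified pairs of the tuple are both non-adjacent in $D$ with probability $O(q^{-2})$. Bonferroni's inequality now gives
$$\frac1q\binom k2\ge1-\lambda\ge(k-1)a_2(v)+\binom{k-1}2\bar a-O(q^{-2}).$$
Hence $a_2(v)\le1/q+O(q^{-2})$. By Markov's inequality, for every $(q+1)$-clique of $D$, the vertices having at most one non-neighbour in it have weight at least $1/4$.

Suppose that such a clique exists. Choose $u_1,\dots,u_T$ successively, each having at most one non-neighbour in the current clique. At step $i$, replace that non-neighbour by $u_i$. If there is none, replace a vertex other than $u_1,\dots,u_{i-1}$, chosen by a fixed rule.

The possible sequences have measure at least $4^{-T}$, so one of them forms a complete $T$-set. Its members are pairwise adjacent in $D$, so none of them is ever replaced. The final clique gives (A), a contradiction.

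**Step 3: $D$ is $q$-partite.** Neighbourhoods in $D_1$ and $D_2$ are $K_q$-free. By (F3) and (7), for $j=1,2$,
$$\lambda\le\lambda_q\Big(\frac{1-a_j(v)}{1-1/q}\Big)^{k-1}+a_{j-1}(v)^{k-1}.$$
If $a_j(v)=1/q+\delta$ with $\delta\ge0$, the first term on the right is at most $\lambda_q-\delta/2$. Therefore
$$a_j(v)\le\frac1q+2\max\big(0,\ a_{j-1}(v)^{k-1}-\gamma q^{1-k}\big).$$
Taking $j=1$ gives $a_1(v)\le1/q+O(q^{-2})$. Taking $j=2$ then gives
$$a_2(v)\le\frac1q+2\big(1-\gamma+O(1/q)\big)q^{1-k}\le\frac1q+\frac1{10q^2}. \tag{8}$$
The last inequality uses $k\ge4$ or $\gamma\ge0.99$.

By (F4), $D$ has a partition into independent sets $V_1,\dots,V_q$. By (8), their weights $y_i$ are at most $1/q+1/(10q^2)$, and hence at least $0.9/q$.

Call a pair *crossing* if it meets two parts. Let $\beta_j$ be the measure of the ordered crossing pairs outside $D_j$. Then
$$\beta_2\le\beta_1,\qquad\beta_2=\bar a-\sum_i y_i^2\le\frac1{10q^2}.$$

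**Step 4: most of each part avoids $\mathcal F$.** Choose $v_i\in V_i$ independently, according to the normalized weights. Let $U_i$ be the set of vertices of $V_i$ that are $D$-adjacent to every $v_j$ with $j\ne i$. Also choose $T+1$ distinct indices uniformly at random.

- The $v_i$ fail to form a $D$-clique with probability at most $\frac12\beta_2(q/0.9)^2<0.1$.
- The expectation of $\sum_i\mu(V_i\setminus U_i)$ is at most $2q\beta_2$. So this sum exceeds $8q\beta_2$ with probability at most $1/4$.
- The tuple of $T+1$ selected vertices has density $O(1)$ with respect to the product measure. So it fails to be complete with probability $O(1/q)$.

Fix a choice for which none of these failures occurs. For each $i$, some complete $T$-set among the $v_j$ omits $v_i$. Since (B) does not occur, each $G[U_i]$ avoids $\mathcal F$. By (F1), the edges inside parts contribute at most
$$\gamma\sum_iy_i^k+k(2/q)^{k-1}\cdot8q\beta_2\le\gamma\sum_iy_i^k+O(\beta_1/q) \tag{9}$$
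to $P_G(\mu)$.

**Step 5: the remaining edges.** If $uv\notin D_1$, then by (7) all other vertices of an edge through $uv$ are non-neighbours of $u$ in $D_0$. So the edges containing a crossing pair outside $D_1$ contribute $O(\beta_1/q)$. Again by (7), these include all edges that contain both a crossing pair and a pair inside a part.

Every edge not yet counted meets $k$ parts and has all its pairs in $D_1$. The ordered tuples meeting $k$ parts have measure $k!\,e_k(y)$, where $e_k$ is the elementary symmetric polynomial. Among them, those whose first two entries are non-adjacent in $D_1$ have measure $(1-O(1/q))\beta_1$. Combining this with (9),
$$\lambda\le k!\,e_k(y)+\gamma\sum_iy_i^k-\big(1-O(1/q)\big)\beta_1\le k!\,e_k(y)+\gamma\sum_iy_i^k.$$

Consider the last expression on the compact set of probability vectors with all $y_i\le2/q$. Replacing $y_i$ and $y_j$ by their average increases $k!\,e_k$ by
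$$\big(1-O(1/q)\big)\frac{k(k-1)}4(y_i-y_j)^2.$$
It decreases $\sum_i y_i^k$ by only $O(1/q)(y_i-y_j)^2$. So the maximum is at the uniform vector, where the value is $\alpha$. This contradicts $\lambda>\alpha$, and Theorem 2 follows. ∎

## 6. Proof of Theorem 1

Call an interval $J\subset(0,1)$ *full* if $\mathbb P\cap J\subseteq\Pi^k$. Apply Theorem 2 to the families of Proposition 8. A single value of $q$ works for all of them, so the nondegenerate interval $\lambda_q+q^{1-k}J_k$ is full.

To reach an interval ending at $1$, define increasing maps on $[0,1)$ by
$$\Phi(1-\sigma^{1-k})=1-(\sigma+1)^{1-k}\quad(\sigma\ge1),\qquad\Upsilon(\gamma)=\Big(\frac{k-1}{k-\gamma}\Big)^{k-1}.$$

**Lemma 10** (Ai, Ding, Liu and Yang [1])**.** *If $\gamma\in\Pi^k$, then $\Phi(\gamma),\Upsilon(\gamma)\in\Pi^k$.*

*Proof.* Let $\gamma=\pi(F)=1-\sigma^{1-k}$. For the lower bounds, let $G_0$ be a large blow-up that avoids $F$ and has density $\gamma-o(1)$.

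*The map $\Phi$.* Let $F'$ have as vertices the words of lengths $1,\dots,k$ over $V(F)$. For every word of length less than $k$, including the empty word, put a copy of $F$ on its one-letter extensions. For every word of length $k$, add the edge formed by its nonempty prefixes.

Join $G_0$ to an independent set $I$ of proportion $1/(\sigma+1)$ by all edges meeting both. The density is $\Phi(\gamma)-o(1)$. Every image of $F$ meets $I$, so an image of $F'$ would have an edge inside $I$. Hence $\pi(F')\ge\Phi(\gamma)$.

Now let $(G,\mu)$ be minimal with $\lambda(G)>\Phi(\gamma)$. If $\mu(U)\ge\sigma/(\sigma+1)$, then the normalized measure of non-edges in $U$ is at most $(1-\lambda(G))\mu(U)^{1-k}<1-\gamma$. So $F\to G[U]$.

Call a $j$-tuple *good* if adding $k-j$ random vertices fails to give an edge with probability less than $(\sigma+1)^{j-k}$. All $1$-tuples are good, and good $k$-tuples are edges. By Markov's inequality, a good $j$-tuple with $j<k$ has good one-vertex extensions of total weight more than $\sigma/(\sigma+1)$. We can therefore map $F'$ to $G$ level by level, keeping every chain of prefixes good. Thus $\pi(F')=\Phi(\gamma)$.

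*The map $\Upsilon$.* Note that $\Upsilon(\gamma)=\max_{0\le s\le1}\big(\gamma s^k+ks^{k-1}(1-s)\big)$. To form $F''$, take a copy of $F$ and a further copy $F_u$ for each of its vertices $u$. For every $v\in V(F_u)$, add an edge consisting of $u$, $v$ and $k-2$ new vertices.

Add to $G_0$ a vertex $v_0$ forming an edge with every $(k-1)$-set. The result has $\lambda\ge\Upsilon(\gamma)-o(1)$. A homomorphism from $F''$ would send some $u$ in the first copy to $v_0$, and then send $F_u$ into $G_0$. So $\pi(F'')\ge\Upsilon(\gamma)$.

Conversely, let $(G,\mu)$ be minimal with $\lambda(G)>\Upsilon(\gamma)$. Since $\lambda(G)\le\Upsilon(\lambda(G-v))$, we have $F\to G-v$ for every $v$. Map the first copy to $G$, and map each $F_u$ away from the image of $u$. Every pair of $G$ lies in an edge, so this extends to $F''\to G$. Thus $\pi(F'')=\Upsilon(\gamma)$. ∎

The inverses of $\Phi$ and $\Upsilon$ preserve $\mathbb P$. Hence both maps send full intervals to full intervals.

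Put $Y(\gamma)=1/(1-\gamma)=\sigma^{k-1}$. The map $\Phi$ adds $1$ to $\sigma$, and $k-1\ge2$. So iterating $\Phi$ on a nondegenerate closed full interval eventually gives a full interval $[u,v]$ with $Y(v)\ge Y(u)+1$.

For $\varepsilon=1-\gamma>0$ we have $\Upsilon(\gamma)=(1+\frac{\varepsilon}{k-1})^{-(k-1)}$, so
$$\gamma<e^{-\varepsilon}\le\Upsilon(\gamma)\le\frac1{1+\varepsilon}.$$
The upper bound gives $Y(\Upsilon(u))\le Y(u)+1$, so $[u,\Upsilon(u)]$ is full. The lower bound shows that the iterates $\Upsilon^n(u)$ increase to $1$. The full intervals $[\Upsilon^n(u),\Upsilon^{n+1}(u)]$, $n\ge0$, therefore cover $[u,1)$. Theorem 1 follows with $\delta_k=1-u$. ∎
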